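\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\one{\mathbf{1}}
\def\wt{\widetilde}
\def\Lip{\mathrm{Lip}}
\newcommand{\qv}[1]{\langle #1\rangle}

\begin{document}

\title{An integral test for strong solutions of the Brox equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask for which environments $W$ the equation
$dX(t)=-\frac12\dot W(X(t))dt+d\cB(t)$ has a strong solution. Strong existence
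and pathwise uniqueness are proved whenever $\int_{0+}dr/\omega(r)=\infty$, where
$\omega(r)$ is the squared local $L^2$ norm of $W(\cdot+r)-W$. This covers the
Brownian environment and every L\'evy environment. A criterion for non-existence
is also proved. For Gaussian environments with stationary increments whose
variance function $\psi$ satisfies a weak scaling condition, the two criteria
meet: there is a strong solution if and only if $\int_{0+}dr/\psi(r)=\infty$. We
also show that the Yamada--Watanabe condition on a modulus of continuity is
necessary, even for uniformly elliptic coefficients. Both criteria come from one
energy inequality for the occupation measure of a planar martingale.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The diffusion introduced by Brox \cite{Bro}, a continuous counterpart of Sinai's
walk \cite{Sin}, is formally the solution of
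\begin{equation}\label{eq}
X(t)=-\frac12\int_0^t\dot W(X(s))\,ds+\cB(t),
\end{equation}
where the noise $\cB$ and the environment $W$ are independent Brownian motions.
The law of $X$ is easy to construct, for much more general $W$. Put
\begin{equation}\label{scale}
S(x)=\int_0^xe^{W(u)}du,\qquad T=S^{-1},\qquad \sigma=e^{W\circ T}.
\end{equation}
For smooth $W$, the substitution $Y=S(X)$ turns \eqref{eq} into
\begin{equation}\label{eqY}
Y(t)=\int_0^t\sigma(Y(s))\,d\cB(s).
\end{equation}
The latter equation involves no derivative of $W$, and it is solved in law by a
time-changed Brownian motion. This is the It\^o--McKean construction. It does not
tell us whether $X$ is determined by $W$ and $\cB$.

Bass and Chen \cite{BC} answered this question positively when $W$ is H\"older
continuous of order greater than $1/2$; see also \cite{FRW,RT}. Hu, L\^e and
Mytnik \cite[Theorem 2.7]{HLM} reached the Brownian environment. They gave a
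meaning to the drift through local time, and applied the criterion of Yamada and
Watanabe \cite{YW} to \eqref{eqY}, using L\'evy's modulus of continuity.

For \eqref{eqY}, the known sufficient conditions for pathwise uniqueness are of
two kinds. Those of Yamada and Watanabe, of Engelbert and Schmidt \cite{ES}, and
the $H^{1/2}$ condition of Champagnat and Jabin \cite{CJ} all give, locally,
\begin{equation}\label{old1}
|\sigma(y)-\sigma(y')|^2\le(f(y)+f(y'))\,h(|y-y'|),\qquad
f\in L^1,\quad\int_{0+}\frac{dr}{h(r)}=\infty,
\end{equation}
with $h$ nondecreasing. Those of Nakao \cite{Nak} and Le Gall \cite{LG} give
\begin{equation}\label{old2}
|\sigma(y)-\sigma(y')|^2\le|f(y)-f(y')|,\qquad f\text{ nondecreasing}.
\end{equation}
In the other direction, the closest earlier work is that of Barlow \cite{Bar}. For
every $\alpha<1/2$ he found $\alpha$-H\"older coefficients $\sigma$, bounded away
from zero, for which \eqref{eqY} has no strong solution. Recently Hess-Childs and
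Rowan \cite{HR} obtained sharp counterexamples for time-dependent drifts in the
plane, where the threshold is different. Thus in dimension one the critical
H\"older exponent is known. To our knowledge, the boundary between existence and
non-existence at that exponent, which is the exponent of the Brox diffusion, has
not been located.

We prove four results. First, \eqref{eq} has a pathwise unique strong solution as
soon as the $L^2$ norms of the increments of $W$ pass an integral test. No
pointwise bound on increments is needed. This contains the theorem of \cite{HLM},
as well as \eqref{old1} and \eqref{old2} for positive nondegenerate $\sigma$, and
it applies to all locally bounded functions in the Besov space
$B^{1/2}_{2,\infty}$. Second, there is no strong solution if a local version of
the test fails on a set of positive measure. Here $W$ is only assumed continuous.
Third, for Gaussian environments with $\psi(r)=\EE|W(x+r)-W(x)|^2$ satisfying a
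weak scaling condition,
\[
\text{\eqref{eq} has a strong solution}\quad\Longleftrightarrow\quad
\int_{0+}\frac{dr}{\psi(r)}=\infty .
\]
Fourth, every modulus of continuity which fails the Yamada--Watanabe condition
admits a uniformly elliptic counterexample.

The test has a simple explanation. Let $Z$ be the difference of two solutions of
\eqref{eqY}. If the solutions sampled the environment evenly, then $Z$ would
behave like a solution of $dZ=\psi(|Z|)^{1/2}d\beta$, with $\beta$ a Brownian
motion, and this can leave zero exactly when $1/\psi$ is integrable. The
difficulty is that the pair $(Y,Z)$ is driven by a single noise. Its occupation
measure is not known to have a density, and might concentrate where the increments
of $W$ are atypical. We get around this with an energy inequality which holds for
all bounded continuous planar martingales. The energy is a sum of two nonnegative
terms. One of them yields uniqueness and the other yields non-existence.

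\smallskip
\textbf{Notations:} We set $1/0=\infty$. The relation $\int_{0+}f=\infty$ means
that $\int_0^\epsilon f=\infty$ for all $\epsilon>0$, and $\int_{0+}f<\infty$ is
its negation. Lebesgue measure is denoted by $|\cdot|$ and the Lipschitz constant
by $\Lip$. We write $X_t$ or $X(t)$ as convenient, and ``ucp'' for convergence in
probability, uniformly on bounded time intervals. The positive constants $c,C$ may
change from line to line.

\section{Main results}

A \emph{potential} is a locally bounded Borel function $W:\RR\to\RR$ such that
\begin{equation}\label{feller}
\int_0^{\pm\infty}\int_0^xe^{W(x)-W(u)}\,du\,dx=\infty .
\end{equation}
This is Feller's condition for non-explosion. For a potential, \eqref{eqY} has a
weak solution, unique in law, which stays in $S(\RR)$ for all time
\cite[Section 5.5]{KS}. Bounded functions are potentials. So is almost every path
of a c\`adl\`ag process with stationary increments. Indeed, the contributions
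$\xi_n$ of the triangles $\{n<u<x<n+1\}$ to \eqref{feller} are then positive and
identically distributed, so
$P(\xi_n>\epsilon\text{ infinitely often})\ge P(\xi_0>\epsilon)\to1$ as
$\epsilon\to0$. The negative half-line is treated in the same way.

We begin with the meaning of the drift. A continuous adapted process $X$ with
$X_0=0$ is called a \emph{$W$-diffusion} if $Y=S(X)$ is a local martingale with
$d\qv Y=e^{2W(X)}dt$. This is the martingale form of the It\^o--McKean
representation. As in \cite{FRW}, the drift is defined by continuous extension. We
start from the identity $\dot W=-e^W(e^{-W})'$.

\begin{proposition}\label{p.drift}
Let $X$ be a $W$-diffusion, and let $g_n\in C^1(\RR)$ converge to $e^{-W}$ in
$L^2_{\rm loc}$. Then the ucp limit
\[
\int_0^t\dot W(X_s)\,ds:=-\lim_{n\to\infty}\int_0^te^{W(X_s)}g_n'(X_s)\,ds
\]
exists, and
\begin{equation}\label{drift}
\int_0^t\dot W(X_s)\,ds=2\int_0^te^{-W(X_s)}dY_s-2X_t .
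\end{equation}
\end{proposition}

For $W\in C^1$ this is the ordinary integral. For Brownian $W$ it is the
Stratonovich integral of local time used in \cite{HLM}, because that integral also
satisfies \eqref{drift} by \cite[Proposition 2.8]{HLM}.

\begin{definition}
A \emph{weak solution} of \eqref{eq} consists of a Brownian motion $\cB$ and a
$W$-diffusion $X$, in a common filtration, for which \eqref{eq} holds. It is
\emph{strong} if $X$ is adapted to the augmented filtration of $\cB$.
\emph{Pathwise uniqueness} holds if any two solutions with the same filtration and
the same $\cB$ are indistinguishable.
\end{definition}

By \eqref{drift}, $X$ solves \eqref{eq} if and only if $S(X)$ solves \eqref{eqY}.
For $R,r>0$ put
\[
\omega_R(r)=\int_{-R}^R|W(x+r)-W(x)|^2dx .
\]

\begin{theorem}[Existence and uniqueness]\label{t.A}
Let $W$ be a potential such that
\begin{equation}\label{test}
\int_{0+}\frac{dr}{\omega_R(r)}=\infty\qquad\text{for every }R>0.
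\end{equation}
Then \eqref{eq} has a strong solution $X$, and pathwise uniqueness holds.
Moreover, let $W_n\in C_c^\infty(\RR)$ be locally uniformly bounded and converge
to $W$ in $L^2_{\rm loc}$. Then the classical solutions $X_n$ with potential $W_n$
and noise $\cB$ converge ucp to $X$.
\end{theorem}

Since $S$ is locally bi-Lipschitz, \eqref{old1} implies $\omega_R(r)\le Ch(Cr)$
and \eqref{old2} implies $\omega_R(r)\le Cr$ for small $r$. Both are therefore
special cases of \eqref{test}. The bound $\omega_R(r)\le C_Rr$ by itself says that
$W$ is locally in $B^{1/2}_{2,\infty}$.

\begin{corollary}\label{c.random}
Almost every path of $W$ satisfies the hypotheses of Theorem \ref{t.A} in each of
the following cases:
\begin{enumerate}
\item[(i)] $W$ is c\`adl\`ag with stationary, square integrable increments, and
$\psi(r)=\EE|W(r)-W(0)|^2$ satisfies $\int_{0+}dr/\psi(r)=\infty$;
\item[(ii)] $W$ is a two-sided L\'evy process.
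\end{enumerate}
\end{corollary}

If such a $W$ is independent of $\cB$, the convergence of $X_n$ shows that $X$ can
be chosen adapted to the filtration of $\cB$ enlarged by $W$. This is the form in
which the Brownian case is stated in \cite{HLM}.

For the converse we measure increments locally. Fix $L\ge1$, and let $\cH_L$ be
the set of functions $h$ supported in $[-L,L]$ with $\Lip(h)\le1$ and $\int h=0$.
Define
\begin{align*}
\gamma_W(x,s)&=\sup_{h\in\cH_L}\Big|\int h(v)\,[W(x+sv+s)-W(x+sv)]\,dv\Big|,\\
D(x,r)&=\min_{r\le s\le2r}\gamma_W(x,s).
\end{align*}
Both are continuous functions when $W$ is continuous.

\begin{theorem}[Non-existence]\label{t.B}
Let $W$ be a continuous potential. Suppose that, for some $L$,
\begin{equation}\label{testB}
\int_{0+}\frac{dr}{D(x,r)^2}<\infty
\end{equation}
for all $x$ in a set of positive Lebesgue measure. Then \eqref{eq} has no strong
solution, and pathwise uniqueness fails. If $W_n\in C_c^\infty(\RR)$ converge to
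$W$ locally uniformly, then no subsequence of the classical solutions $X_n$
converges ucp.
\end{theorem}

In the next two theorems the criteria match exactly.

\begin{theorem}[Gaussian environments]\label{t.C}
Let $W$ be a continuous centered Gaussian process with stationary increments, and
let $\psi(r)=\EE|W(r)-W(0)|^2$. Assume that for some $0<\alpha_1\le\alpha_2<2$ and
$r_*>0$, the function $\psi$ is positive on $(0,r_*]$ and
\begin{equation}\label{scaling}
c\Big(\frac sr\Big)^{\alpha_1}\le\frac{\psi(s)}{\psi(r)}\le
C\Big(\frac sr\Big)^{\alpha_2},\qquad0<r\le s\le r_*.
\end{equation}
If $\int_{0+}dr/\psi(r)=\infty$, then for almost every $W$ equation \eqref{eq} has
a pathwise unique strong solution. If $\int_{0+}dr/\psi(r)<\infty$, then for
almost every $W$ it has no strong solution and pathwise uniqueness fails.
\end{theorem}

For a fractional Brownian environment, there is thus a strong solution if and only
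if the Hurst index is at least $1/2$. For a finer example, let $p\ge0$ and take
$\psi(r)=r\log^p(1/r)$ near zero; such a process exists by P\'olya's criterion.
Its paths are locally H\"older continuous of every order below $1/2$, as Brownian
paths are. There is a strong solution if and only if $p\le1$.

\begin{theorem}[Necessity of the Yamada--Watanabe condition]\label{t.D}
Let $\rho:(0,1]\to(0,\infty)$ be nondecreasing, with
$\int_{0+}\rho(r)^{-2}dr<\infty$. There is a continuous $\sigma:\RR\to[1/2,2]$
with $|\sigma(y+r)-\sigma(y)|\le\rho(r)$ for all $y\in\RR$ and $r\in(0,1]$, for
which \eqref{eqY} has no strong solution and pathwise uniqueness fails.
\end{theorem}

\begin{remark}
We do not claim that \eqref{test} and \eqref{testB} exhaust all deterministic
potentials. Condition \eqref{scaling} is used only for the second half of Theorem
\ref{t.C}, and we do not know whether it can be dropped. Unlike \cite{YW,CJ}, we
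do not treat degenerate or time-dependent coefficients.
\end{remark}

Section \ref{s.prelim} states three auxiliary estimates and proves Proposition
\ref{p.drift}. The theorems are derived from these estimates in Sections
\ref{s.A}--\ref{s.CD}. The estimates themselves are proved in Sections
\ref{s.energy}--\ref{s.gauss}.

\section{Preliminaries and proof of Proposition \ref{p.drift}}\label{s.prelim}

We use the theorem of Yamada and Watanabe \cite{YW} that weak existence and
pathwise uniqueness imply strong existence. We also use the following consequence
of Tanaka's formula. If $M$ is a bounded continuous martingale with deterministic
$M_0$, then for Borel $f\ge0$,
\begin{equation}\label{tanaka}
\EE\int_0^\infty f(M)\,d\qv M=\int f(a)g_M(a)\,da,\qquad
g_M(a)=\EE|M_\infty-a|-|M_0-a| .
\end{equation}
In particular, $0\le g_M\le\EE|M_\infty-M_0|$ and $\Lip(g_M)\le2$.

The \emph{occupation matrix} of a pair $(Y,Z)$ of bounded continuous martingales
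is the finite, nonnegative definite, matrix-valued measure $\mu=(\mu_{ij})$ on
$\RR^2$ given by
\[
\int f\,d\mu=\EE\int_0^\infty f(Y_t,Z_t)\,d\Sigma_t,\qquad
\Sigma=\begin{pmatrix}\qv Y&\qv{Y,Z}\\ \qv{Y,Z}&\qv Z\end{pmatrix}.
\]

\begin{proposition}\label{p.energy}
Let $Y,Z$ be bounded continuous martingales starting from $0$, with occupation
matrix $\mu$. Let $I$ be a compact interval containing all values of $Y$.

{\rm(i)} If $\phi\in C^1(\RR^2)$ vanishes on $\{z\le z_0\}$ for some $z_0>0$, then
\begin{multline*}
\Big|2\,\EE\int_0^{Z_\infty}\phi(Y_\infty,z)\,dz-\int\partial_y\phi\,d\mu_{12}
-\int\partial_z\phi\,d\mu_{22}\Big|^2\\
\le\EE|Y_\infty|\,\EE|Z_\infty|\int_{I\times\RR}|\partial_y\phi|^2\,dy\,dz .
\end{multline*}

{\rm(ii)} If $\mu$ has a density $\cA$ on $\{z\ne0\}$, then
\[
\int_{\{z\neq0\}}\det\cA\,dy\,dz\le2\,\EE|Y_\infty|\,\EE|Z_\infty| .
\]
\end{proposition}

Part (ii) is a relative of Krylov's estimate \cite{Kry} and of Serre's determinant
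inequalities for positive tensors \cite{Ser}. What matters here is that the right
side is small when $Z$ is small.

The second estimate says that, in a rough potential, one diffusion cannot follow
an affine function of another.

\begin{proposition}\label{p.cost}
Let $\kappa,L\ge1$ and $\Lambda=6\kappa^2(L+1)$. There are
$\epsilon_0\in(0,1/8]$ and $c>0$, depending only on $\kappa$ and $L$, with the
following property. Let $w$ be continuous with $|w|\le\log\kappa$, and define
$\sigma$ from $w$ by \eqref{scale}. Let $Y,Y'$ be continuous adapted processes and
$Z=Y'-Y$. Suppose the initial values are deterministic, with $|Y_0|\le1$ and
$1/2\le|Z_0|\le2$. Put
\[
\zeta=1\wedge\inf\{t:|Y_t|\ge\Lambda\text{ or }|Z_t|\notin(1/4,4)\}.
\]
Assume that up to time $\zeta$ both processes are martingales, with
\[
d\qv Y=\sigma(Y)^2dt,\qquad d\qv{Y'}=\sigma(Y')^2dt,\qquad
d\qv Z\le\epsilon_0^2\,dt .
\]
Then for all $c_1,c_2\in\RR$,
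\[
\EE\qv{c_1Y+c_2Z}_\zeta\ge c\,(c_1^2+c_2^2)
\min_{1/(4\kappa)\le s\le4\kappa}\gamma_w(0,s)^2 .
\]
\end{proposition}

\begin{proposition}\label{p.gauss}
Under the assumptions of Theorem \ref{t.C}, and with $L=6$, there is $r_1>0$ such
that $\EE D(x,r)^{-2}\le C/\psi(r)$ for all $x\in\RR$ and $0<r\le r_1$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p.drift}]
The function $f_n(y)=\int_0^yg_n(T(a))\,da$ has a locally Lipschitz derivative on
$S(\RR)$, and $f_n''=(g_n'e^{-W})\circ T$ almost everywhere. The It\^o--Tanaka and
occupation formulas give
\[
f_n(Y_t)=\int_0^tg_n(X_s)\,dY_s+\frac12\int_0^te^{W(X_s)}g_n'(X_s)\,ds .
\]
We have $f_n\to T$ locally uniformly. The local time of $Y$ at time $t$ is bounded
and has compact support in $S(\RR)$, so
$\int_0^t|g_n(X)-e^{-W(X)}|^2d\qv Y\to0$ almost surely. Hence the stochastic
integrals converge ucp to $\int e^{-W(X)}dY$. This proves that the limit exists
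and satisfies \eqref{drift}.
\end{proof}

\section{Strong solution - Proof of Theorem \ref{t.A}}\label{s.A}

Uniqueness and convergence both follow from a stability estimate.

\begin{proposition}\label{p.stab}
Let $W,\wt W$ be potentials bounded in absolute value by $K$ on $[-R-1,R+1]$. Put
\[
\Delta=\|W-\wt W\|_{L^2([-R-1,R+1])},\qquad C_0=e^{2K}\sqrt{2R+2}.
\]
Let $X,\wt X$ be solutions for $W,\wt W$ with the same filtration and the same
$\cB$, and let $\tau=\inf\{t:|X_t|\vee|\wt X_t|=R\}$. If $C_0\Delta<\epsilon\le1$,
then for all $\lambda>0$,
\begin{equation}\label{stab}
\lambda P\Big(\sup_{t\le\tau}|X_t-\wt X_t|>\lambda\Big)\le
C\epsilon+C\Big(\int_{C_0\Delta}^\epsilon\frac{dr}{\omega_R(r)+\Delta^2}\Big)^{-1},
\end{equation}
where $C$ depends only on $K$ and $R$.
\end{proposition}

\begin{proof}
We stop all processes at $\tau$, and may then set $W=\wt W=0$ outside
$[-R-1,R+1]$. Define $\wt S,\wt T,\wt\sigma$ from $\wt W$ by \eqref{scale}. The
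slopes of $T$ and $\wt T$ lie in $[e^{-K},e^K]$, and $\sup|T-\wt T|\le C_0\Delta$.
Put $Y=S(X)$, $\wt Y=\wt S(\wt X)$ and $Z=\wt Y-Y$. These are bounded martingales
starting from $0$, and $\EE\tau\le e^{2K}\EE Y_\infty^2<\infty$. Let
$m=\EE|Z_\infty|=2\EE Z_\infty^+$.

Take a nondecreasing $\varphi\in C^1(\RR)$ which goes from $0$ to $1$, with
$\varphi'$ compactly supported in $(C_0\Delta,\epsilon)$. Let $T_j,\wt T_j$ be the
convolutions of $T,\wt T$ with the same standard mollifiers, and set
\[
r_j(y,z)=\wt T_j(y+z)-T_j(y),\qquad\phi_j=\varphi\circ r_j .
\]
For $z\ge0$ we have $e^{-K}z-C_0\Delta\le r_j\le e^Kz+C_0\Delta$, and $r_j$
increases with $z$. So $\phi_j$ is admissible in Proposition \ref{p.energy}(i),
and it equals $1$ for $z\ge2e^K\epsilon$. Consequently
\begin{equation}\label{A1}
2\,\EE\int_0^{Z_\infty}\phi_j(Y_\infty,z)\,dz\ge m-4e^K\epsilon .
\end{equation}

The reason for this choice is that $r_j(Y,Z)$ approximates $\wt X-X$, in which the
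noise cancels. Before $\tau$ we have $dY=\sigma(Y)d\cB$ and
$dZ=(\wt\sigma(\wt Y)-\sigma(Y))d\cB$. Therefore
\begin{multline}\label{A2}
\int\partial_y\phi_j\,d\mu_{12}+\int\partial_z\phi_j\,d\mu_{22}\\
=\EE\int_0^\tau\varphi'(r_j(Y,Z))\,\big(\wt\sigma(\wt Y)-\sigma(Y)\big)
\big[(\wt T_j'\wt\sigma)(\wt Y)-(T_j'\sigma)(Y)\big]dt .
\end{multline}
Both $T_j'\sigma$ and $\wt T_j'\wt\sigma$ tend to $1$ boundedly and almost
everywhere. By \eqref{tanaka}, $Y$ and $\wt Y$ spend no time in a null set before
$\tau$. Hence \eqref{A2} tends to $0$.

By dominated convergence and the substitution $y=S(x)$, $y+z=\wt S(x+r)$,
\begin{align*}
&\lim_{j\to\infty}\int_{S([-R,R])\times\RR}|\partial_y\phi_j|^2\,dy\,dz\\
&\qquad=\int\varphi'(r)^2\int_{-R}^R\big(e^{-\wt W(x+r)}-e^{-W(x)}\big)^2
e^{W(x)+\wt W(x+r)}\,dx\,dr\le C\mathcal E,
\end{align*}
where $\mathcal E=\int\varphi'(r)^2(\omega_R(r)+\Delta^2)\,dr$. Proposition
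\ref{p.energy}(i) and \eqref{A1} now give $m-4e^K\epsilon\le C\sqrt{m\mathcal E}$.
Thus $m\le C\epsilon+C\mathcal E$.

The function $\omega_R$ is continuous. Take $\varphi'$ proportional to
$\chi/(\omega_R+\Delta^2+\eta)$, where $\eta>0$ and $\chi$ is a nonzero continuous
function with $0\le\chi\le1$ and compact support in $(C_0\Delta,\epsilon)$. Then
\[
\mathcal E\le\Big(\int\frac{\chi(r)\,dr}{\omega_R(r)+\Delta^2+\eta}\Big)^{-1}.
\]
Letting $\chi\uparrow1$ and $\eta\downarrow0$, we see that $m$ is bounded by the
right side of \eqref{stab}. Finally $|X-\wt X|\le e^K|Z|+\epsilon$. So
\eqref{stab} follows from Doob's inequality if $\lambda>2\epsilon$, and it is
trivial otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
Take $\wt W=W$. By \eqref{test}, the right side of \eqref{stab} equals
$C\epsilon$. Letting $\epsilon\to0$ and then $R\to\infty$ proves pathwise
uniqueness. The Yamada--Watanabe theorem, applied to \eqref{eqY}, gives strong
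existence.

Next take $\wt W=W_n$. Then $\Delta\to0$, and the integral in \eqref{stab} tends
to infinity by Fatou's lemma. As $\epsilon$ is arbitrary,
$\sup_{s\le\tau}|X(s)-X_n(s)|\to0$ in probability. If this supremum is less than
$1$ and $\sup_{s\le t}|X(s)|<R-1$, then $\tau>t$. Letting $R\to\infty$ gives ucp
convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.random}]
We have already checked \eqref{feller}. In case (i),
$\EE\omega_R(r)=2R\psi(r)$. For a probability density $f$ on $(0,\epsilon)$, the
Cauchy--Schwarz inequality gives
$(\int_0^\epsilon dr/\omega_R)^{-1}\le\int f^2\omega_R\,dr$. Taking $f$
proportional to $(\psi+\eta)^{-1}$, we get
\[
\EE\Big[\Big(\int_0^\epsilon\frac{dr}{\omega_R(r)}\Big)^{-1}\Big]\le
2R\Big(\int_0^\epsilon\frac{dr}{\psi(r)+\eta}\Big)^{-1},
\]
which tends to $0$ with $\eta$. Applying this to rational $\epsilon$ and integer
$R$ proves \eqref{test}.

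In case (ii), removing the jumps of size greater than $n$ leaves a L\'evy process
with $\psi(r)\le C_nr$ for $r\le1$, to which (i) applies. On a given bounded
interval it coincides with $W$ for all large $n$.
\end{proof}

\begin{remark}
A Brownian path satisfies $\omega_R(r)\le Cr$ for $r\le1$, with a random constant
\cite{Roy}. With $\epsilon=\sqrt\Delta$, the right side of \eqref{stab} is then
$O(1/\log(1/\Delta))$. For polygonal approximations of the environment with mesh
$|\pi|$, this gives the rate $1/\log(1/|\pi|)$ of convergence to the Brox
diffusion.
\end{remark}

\section{Non-existence - Proof of Theorem \ref{t.B}}\label{s.B}

A strong solution is stable under small perturbations of the noise, and we show
that \eqref{testB} forbids this. This way of detecting extra randomness is
familiar from the work of Tsirelson \cite{Tsi}.

\subsection{Perturbation of the noise}
Suppose there is a strong solution. It has the form $X=\Phi(\cB)$ for a Borel map
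$\Phi$ on path space. On the Wiener space of a planar Brownian motion
$(\cB,\cB^\perp)$, put
\[
\cB'=\theta\cB+\sqrt{1-\theta^2}\,\cB^\perp,\qquad X'=\Phi(\cB'),\qquad0<\theta<1.
\]
Then $X'$ is a solution driven by $\cB'$. As $\theta\uparrow1$, the process $\cB'$
converges to $\cB$ and always has the same law. Lusin's theorem therefore shows
that $X'\to X$ ucp. From now on $\theta\uparrow1$ along a sequence for which this
convergence is almost sure. No constant below depends on $\theta$.

By \eqref{testB} there are $r_1>0$ and a compact set $\Gamma$ of positive measure
on which $\int_0^{r_1}D(x,r)^{-2}dr$ is bounded. Take $R>1$ with
$\Gamma\subset(-R+1,R-1)$, and stop all processes at
$\tau=\inf\{t:|X_t|\vee|X_t'|=R\}$. We may then take $W$ to be continuous and
constant on each side of $[-R,R]$. After decreasing $r_1$, this does not affect
$D$ on $\Gamma\times(0,r_1]$. Fix $\kappa$ with $|W|\le\log\kappa$, and take
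$\Lambda,\epsilon_0$ from Proposition \ref{p.cost}.

Put $Y=S(X)$, $Y'=S(X')$, $Z=Y'-Y$ and $A=S(\Gamma)$. The time $\tau$ is at most
the exit time of $X$ from $(-R,R)$, which has finite mean. By bounded convergence,
\begin{equation}\label{B0}
\EE|Z_\infty|\to0\qquad\text{as }\theta\uparrow1.
\end{equation}
Before $\tau$,
\begin{equation}\label{B1}
d\qv Z=\big[(\sigma(Y')-\sigma(Y))^2+2(1-\theta)\sigma(Y)\sigma(Y')\big]dt .
\end{equation}
This rate is strictly positive. By \eqref{tanaka}, almost surely $Z_t\ne0$ for
almost every $t<\tau$.

For $z\ne0$ consider the boxes
\begin{align*}
Q(y,z)&=\{(y',z'):|y'-y|\le|z|,\ 1/2\le z'/z\le2\},\\
Q^*(y,z)&=\{(y',z'):|y'-y|<\Lambda|z|,\ 1/4<z'/z<4\},
\end{align*}
and the functions
\begin{align*}
u(y,z)&=z^{-2}\,\EE\int_0^\tau\one_{Q(y,z)}(Y_t,Z_t)\,dt,\\
D_*(y,z)&=\min\{\gamma_W(T(y),s):|z|/(4\kappa)\le s\le4\kappa|z|\}.
\end{align*}
Let $U=\{(y,z):y\in A,\ 0<|z|\le r_0\}$. If $2^J\ge4\kappa$, then
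$D_*(y,z)^{-2}\le\sum_{|j|\le J}D(T(y),2^j|z|)^{-2}$. Hence, for $r_0$ small,
\begin{equation}\label{B2}
\int_UD_*^{-2}\,dy\,dz<\infty .
\end{equation}
We fix $r_0$ so small that the following also holds for all $\theta$ close to $1$:
if $(y,z)\in U$ and $(Y_t,Z_t)$ is in the closure of $Q^*(y,z)$, then $t<\tau$ and
the rate in \eqref{B1} is at most $\epsilon_0^2$. This is possible because
$\sigma$ is uniformly continuous.

\subsection{Averaging over linear maps}
Let $(\beta,\lambda)$ be independent of the Brownian motions and uniformly
distributed on $\Pi=[-4\Lambda,4\Lambda]\times[1/4,4]$. Adjoin it to the initial
$\sigma$-field. Then $(Y+\beta Z,\lambda Z)$ is a pair of bounded martingales. For
$Z_t\ne0$ the map $(\beta,\lambda)\mapsto(Y_t+\beta Z_t,\lambda Z_t)$ has Jacobian
$Z_t^2$. So the occupation matrix of this pair has, on $\{z\ne0\}$, the density
\begin{equation}\label{B3}
\cA(y,z)=\frac1{|\Pi|}\,\EE\int_0^\tau
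\one_{\{Z_t\ne0,\ (\beta_t,\lambda_t)\in\Pi\}}\,Z_t^{-2}\,P_t\,d\Sigma_t\,P_t^\top,
\end{equation}
where $\Sigma$ is the bracket matrix of $(Y,Z)$ and
\[
\beta_t=\frac{y-Y_t}{Z_t},\qquad\lambda_t=\frac z{Z_t},\qquad
P_t=\begin{pmatrix}1&\beta_t\\0&\lambda_t\end{pmatrix}.
\]
Proposition \ref{p.energy}(ii) gives
\begin{equation}\label{B4}
\int_U\det\cA\,dy\,dz\le C\,\EE|Z_\infty| .
\end{equation}

\subsection{Lower bound for the determinant}
We claim that
\begin{equation}\label{B5}
\det\cA\ge c\,D_*^2\,u^2\qquad\text{on }U.
\end{equation}
Fix $(y,z)\in U$, and write $Q,Q^*$ for its boxes. While $(Y_t,Z_t)\in Q^*$, the
indicator in \eqref{B3} equals one, $|Z_t|\le4|z|$, and $P_t^{-1}$ is bounded.
Since $d\qv Y\ge\kappa^{-2}dt$, it follows that $\operatorname{tr}\cA\ge cu$. The
larger eigenvalue of $\cA$ is at least half the trace. So it suffices to prove,
for every unit vector $e=(e_1,e_2)$,
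\begin{equation}\label{B6}
e^\top\cA e\ge c\,D_*^2\,u .
\end{equation}

Set $t_0=0$ and
\begin{align*}
s_k&=\inf\{t\ge t_{k-1}:(Y_t,Z_t)\in Q\},\\
t_k&=(s_k+z^2)\wedge\inf\{t\ge s_k:(Y_t,Z_t)\notin Q^*\}.
\end{align*}
By continuity $s_k\to\infty$, so the intervals $[s_k,t_k]$ cover the time spent in
$Q$. Thus
\begin{equation}\label{B7}
u\le\sum_kP(s_k<\infty).
\end{equation}
On $\{s_k<\infty\}$ and for $t\in[s_k,t_k]$, put $V_t=e_1\beta_t+e_2\lambda_t$ and
\[
M^k_t=\int_{s_k}^t(e_1\,dY+V\,dZ),\qquad
N^k_t=e_1(Y_t-Y_{s_k})+V_{s_k}(Z_t-Z_{s_k}).
\]
Both processes are set to zero on $\{s_k=\infty\}$. As $e^\top P_t=(e_1,V_t)$,
formula \eqref{B3} gives
\begin{equation}\label{B8}
e^\top\cA e\ge cz^{-2}\sum_k\EE\qv{M^k}_{t_k}.
\end{equation}

We now compare $M^k$ with $N^k$. From $V_tZ_t=e_1(y-Y_t)+e_2z$ we get
$N^k_t=(V_{s_k}-V_t)Z_t$. Hence $dN^k=dM^k+(N^k/Z)\,dZ$. Using $|Z|\ge|z|/4$ and
$t_k-s_k\le z^2$, we obtain
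\begin{align*}
\EE\qv{N^k}_{t_k}&\le2\,\EE\qv{M^k}_{t_k}
+32\epsilon_0^2z^{-2}\,\EE\int_{s_k}^{t_k}(N^k_t)^2dt\\
&\le2\,\EE\qv{M^k}_{t_k}+32\epsilon_0^2\,\EE\qv{N^k}_{t_k}.
\end{align*}
Since $\epsilon_0\le1/8$, this gives $\EE\qv{N^k}_{t_k}\le4\,\EE\qv{M^k}_{t_k}$.

Condition on $\cF_{s_k}$, on the event $\{s_k<\infty\}$. The processes
\[
|z|^{-1}\big(Y(s_k+z^2t)-y\big),\qquad|z|^{-1}\big(Y'(s_k+z^2t)-y\big)
\]
satisfy the assumptions of Proposition \ref{p.cost} for $w(v)=W(T(y)+|z|v)$, with
$\zeta=(t_k-s_k)/z^2$. Here $\gamma_w(0,s)=\gamma_W(T(y),|z|s)$. Also
$e_1^2+V_{s_k}^2\ge c$, because $P_{s_k}^{-1}$ is bounded. Therefore
\[
\EE\qv{N^k}_{t_k}\ge c\,z^2D_*^2\,P(s_k<\infty).
\]
Together with \eqref{B7} and \eqref{B8}, this proves \eqref{B6}, and hence
\eqref{B5}.

\subsection{Conclusion}
By the Cauchy--Schwarz inequality, \eqref{B2}, \eqref{B5} and \eqref{B4},
\begin{equation}\label{B9}
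\Big(\int_Uu\Big)^2\le\int_UD_*^{-2}\int_UD_*^2u^2\le C\,\EE|Z_\infty| .
\end{equation}
On the other hand, apply Fubini's theorem to the definition of $u$, and keep only
those $z$ with $1\le z/Z_t\le2$. This gives
\[
\int_Uu\ge\EE\int_0^\tau\one_{\{0<|Z_t|\le r_0/2\}}
\frac{\big|A\cap[Y_t-|Z_t|,Y_t+|Z_t|]\big|}{2|Z_t|}\,dt .
\]
Let $\tau_0$ be the exit time of $X$ from $(-R+1,R-1)$. Almost surely, for almost
every $t<\tau_0$, we have $Z_t\to0$ along our sequence, and eventually $t<\tau$
and $Z_t\ne0$. The integrand then tends to $1$ if $S(X_t)$ is a density point of
$A$. By Lebesgue's density theorem, \eqref{tanaka} and Fatou's lemma,
\[
\liminf_{\theta\uparrow1}\int_Uu\ge\EE\int_0^{\tau_0}\one_A(S(X_t))\,dt .
\]
The right side is positive, since $|A|>0$ and the expected local time of $S(X)$ at
$\tau_0$ is positive throughout $S((-R+1,R-1))$. This contradicts \eqref{B9} and
\eqref{B0}.

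So there is no strong solution. A weak solution exists, and therefore pathwise
uniqueness fails by the Yamada--Watanabe theorem. Finally, suppose a subsequence
of $X_n$ converges ucp, and let $S_n$ be the scale function of $W_n$. Then we can
pass to the limit in $S_n(X_n)=\int e^{W_n(X_n)}d\cB$. The limit is a strong
solution, which is impossible. \qed

\section{Integral tests - Proofs of Theorems \ref{t.C} and \ref{t.D}}\label{s.CD}

\begin{proof}[Proof of Theorem \ref{t.C}]
The first assertion is a case of Corollary \ref{c.random}. If
$\int_{0+}dr/\psi<\infty$, then for small $r_1$ Proposition \ref{p.gauss} gives
\[
\EE\int_0^1\int_0^{r_1}D(x,r)^{-2}\,dr\,dx<\infty .
\]
So almost surely \eqref{testB} holds for almost every $x\in[0,1]$, and Theorem
\ref{t.B} applies.
\end{proof}

The following test functions are used here and in Section \ref{s.gauss}. Fix a
smooth odd $h_0\in\cH_1$ which is positive on $(0,1)$, and let
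$\Psi=h_0(\cdot-1)-h_0$. For fixed $x$ put
\[
G(b,s)=\int\Psi(v-b)\,W(x+sv)\,dv .
\]
Taking $h=h_0(\cdot-b)$ in the definition of $\gamma_W$, we get
\begin{equation}\label{G}
\gamma_W(x,s)\ge|G(b,s)|,\qquad0\le b\le L-1.
\end{equation}
The Fourier transform
\[
\widehat\Psi(t)=\int\Psi(v)e^{itv}dv=2i(e^{it}-1)\int_0^1h_0(v)\sin(tv)\,dv
\]
has no zero in $(0,\pi]$, and $|\widehat\Psi(t)|\le C(1\wedge t^2)$.

\begin{proof}[Proof of Theorem \ref{t.D}]
We first regularize $\rho$ by the usual envelope construction. The numbers
$q_n=2^{-n}\rho(2^{-n})^{-2}$, $n\ge0$, are summable. So are
$\bar q_n=\sum_{j\ge0}2^{-|n-j|/2}q_j$. Moreover $\bar q_n\ge q_n$ and
$2^{-1/2}\le\bar q_{n+1}/\bar q_n\le2^{1/2}$. Hence $a_n=(2^n\bar q_n)^{-1/2}$
satisfies
\begin{equation}\label{an}
a_n\le\rho(2^{-n}),\qquad2^{-3/4}\le\frac{a_{n+1}}{a_n}\le2^{-1/4},\qquad
\sum_n2^{-n}a_n^{-2}<\infty .
\end{equation}
Let $W(x)=\eta\sum_{j\ge0}a_j\cos(2^jx)$, with $\eta>0$ so small that
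$|W|\le\log2$. Define $\sigma$ by \eqref{scale}. Then $1/2\le\sigma\le2$ and
$\Lip(T)\le2$. For $r\le1$ with $2^{-n}\le r<2^{1-n}$, \eqref{an} gives
\[
|\sigma(y+r)-\sigma(y)|\le C\eta\sum_ja_j(1\wedge2^jr)\le C\eta a_n\le
C\eta\rho(r),
\]
with $C$ absolute. We take $\eta\le1/C$.

It remains to check \eqref{testB}. Let $2^{-n}\le s<2^{1-n}$ and $t_j=2^js$, so
that $t_n\in[1,2)$. We have
\[
G(b,s)=\eta\operatorname{Re}\sum_ja_j\widehat\Psi(t_j)\,e^{i2^jx}e^{it_jb}.
\]
Every frequency $\pm t_j$ other than $t_n$ is at distance at least $1/2$ from
$t_n$. Therefore
\[
\Big|\frac1{L-1}\int_0^{L-1}G(b,s)e^{-it_nb}\,db\Big|\ge
\frac\eta2a_n|\widehat\Psi(t_n)|-\frac{4\eta}{L-1}\sum_ja_j|\widehat\Psi(t_j)| .
\]
The last sum is at most $Ca_n$ by \eqref{an}, and $|\widehat\Psi|\ge c$ on
$[1,2]$. For a large fixed $L$, \eqref{G} thus gives $\gamma_W(x,s)\ge c\eta a_n$
for every $x$. Hence $D(x,r)\ge c\eta a_n$ when $n\ge1$ and
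$2^{-n}\le r<2^{1-n}$. By \eqref{an}, condition \eqref{testB} holds for all $x$,
and Theorem \ref{t.B} applies.
\end{proof}

\section{Proof of Proposition \ref{p.energy}}\label{s.energy}

Let $\nu$ be the law of $(Y_\infty,Z_\infty)$. It\^o's formula says that, in the
sense of distributions on $\RR^2$,
\[
\partial_y^2\mu_{11}+2\partial_y\partial_z\mu_{12}+\partial_z^2\mu_{22}
=2(\nu-\delta_{(0,0)}).
\]
Let $k_\eta$ be a standard mollifier supported in $(-\eta,\eta)$. Denote by
$p,q,s,n$ the convolutions of $\mu_{11},\mu_{12},\mu_{22},\nu$ with
$k_\eta(y)k_\eta(z)$. These functions are smooth and compactly supported, with
$p,s,n\ge0$ and $q^2\le ps$. Put
\[
F(y,z)=\int_z^\infty p(y,z')\,dz',\qquad N(y,z)=\int_z^\infty n(y,z')\,dz'.
\]
Applying \eqref{tanaka} to $Y$ and to $Z$ gives
\begin{equation}\label{E1}
0\le F\le\EE|Y_\infty|,\qquad\int s(y,z)\,dy\le\EE|Z_\infty|
\quad\text{for all }z.
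\end{equation}

The mollified Dirac mass vanishes on the half-plane $H=\{z\ge\eta\}$. Integrating
the mollified equation from $z$ to infinity, we find
\begin{equation}\label{E2}
\partial_y^2F-2\partial_yq-\partial_zs=2N\qquad\text{on }H.
\end{equation}
All these functions vanish outside a bounded part of $H$. Multiply \eqref{E2} by
$F$ and integrate by parts over $H$. Since $\partial_zF=-p$, the result is
\[
\int_H\big[(\partial_yF)^2-2q\,\partial_yF+ps\big]
=\int F(y,\eta)s(y,\eta)\,dy-2\int_HNF .
\]
Completing the square, and using $NF\ge0$ and \eqref{E1}, we arrive at the energy
inequality
\begin{equation}\label{E3}
\int_H(\partial_yF-q)^2+\int_H(ps-q^2)\le\EE|Y_\infty|\,\EE|Z_\infty| .
\end{equation}
Both integrands are nonnegative.

To prove (i), take $\eta<z_0$, multiply \eqref{E2} by $\phi$ and integrate by
parts. There is no boundary term, and we get
\[
2\int_HN\phi-\int_H(q\,\partial_y\phi+s\,\partial_z\phi)
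=-\int_H(\partial_yF-q)\,\partial_y\phi .
\]
By Fubini's theorem, $\int_HN\phi$ is the integral of the continuous function
$\int_0^z\phi(y,z')\,dz'$ against $n$. So, as $\eta\to0$, the left side converges
to the expression estimated in (i). On $H$, the function $\partial_yF-q$ vanishes
unless $y$ is within $\eta$ of $I$ and $z\le\|Z\|_\infty+\eta$. The
Cauchy--Schwarz inequality and \eqref{E3} now give (i).

In the situation of (ii), $ps-q^2\to\det\cA$ almost everywhere on $\{z>0\}$, by
Lebesgue's differentiation theorem. Fatou's lemma and \eqref{E3} bound the
integral of $\det\cA$ over $\{z>0\}$. The same argument for $(Y,-Z)$ deals with
$\{z<0\}$. \qed

\section{Proof of Proposition \ref{p.cost}}\label{s.cost}

All processes are stopped at $\zeta$, and all constants depend only on $\kappa$
and $L$. Define $S,T$ from $w$ by \eqref{scale}. Put $X=T(Y)$, $X'=T(Y')$ and
$I=[-\Lambda+1,\Lambda-1]$. We may assume $c_1^2+c_2^2=1$. Let
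\[
\xi=\big(\EE\qv{c_1Y+c_2Z}_\zeta\big)^{1/2}.
\]
We must find $s$ with $1/(4\kappa)\le|s|\le4\kappa$ and $\gamma_w(0,|s|)\le C\xi$.
Since $\gamma_w\le C$, we may assume that $\xi$ is smaller than any prescribed
constant.

\smallskip\emph{Step 1: the expected local time is bounded below on $I$.}
There is $p_0\in(0,1]$ such that a Brownian motion started in $[-1,1]$ has
probability at least $p_0$ of hitting $\Lambda$ before $-\Lambda$ and before time
$\kappa^{-2}$. Put $\epsilon_0=\sqrt{p_0}/8$. By Doob's inequality,
\[
P\Big(\sup_{t\le\zeta}|Z_t-Z_0|\ge1/4\Big)\le16\epsilon_0^2\le p_0/2 .
\]
The process $Y$ is a Brownian motion run at speed at least $\kappa^{-2}$ until
$\zeta$. It follows that $P(Y_\zeta=\Lambda)\ge p_0/2$, and likewise for
$-\Lambda$. Let $g=g_Y$, as in \eqref{tanaka}. Then $g(a)=2\EE(Y_\zeta-a)^+$ for
$a\ge Y_0$, and $g(a)=2\EE(Y_\zeta-a)^-$ for $a\le Y_0$. Hence $g\ge p_0$ on $I$.

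\smallskip\emph{Step 2: an affine image of $Y'$ is close to $Y$.}
We have $\EE\qv Y_\zeta=\int g\ge p_0$. The triangle inequality gives
$|c_1|\sqrt{p_0}\le\xi+\epsilon_0$. So $|c_1|\le1/4$ if $\xi\le\epsilon_0$. Then
$|c_2|\ge1/2$ and
\[
c_1Y+c_2Z=c_2(Y'-bY),\qquad b=1-c_1/c_2\in[1/2,3/2].
\]
Put
\[
\wt S=Y_0+\frac{S-Y_0'}b,\qquad\wt T=\wt S^{-1},\qquad\wt w=w-\log b,\qquad
\wt Y=\wt S(X').
\]
Then $\wt S'=e^{\wt w}$, $d\qv{\wt Y}=e^{2\wt w(X')}dt$, $\wt Y_0=Y_0$ and
$\EE\qv{\wt Y-Y}_\zeta\le C\xi^2$. By the Kunita--Watanabe inequality,
$d\qv{\wt Y-Y}\ge(e^{\wt w(X')}-e^{w(X)})^2dt$. Since $\zeta\le1$, we deduce
\begin{equation}\label{C1}
\EE\int_0^\zeta\big(|\wt Y-Y|+|\wt w(X')-w(X)|\big)\,dt\le C\xi .
\end{equation}
Also, by \eqref{tanaka},
\begin{equation}\label{C2}
\sup|g_{\wt Y}-g|\le\EE|\wt Y_\zeta-Y_\zeta|\le C\xi .
\end{equation}

\smallskip\emph{Step 3: comparison of occupation measures.}
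Let $H$ be a Lipschitz function supported in $I$. Put $f=H/g$ on $I$ and $f=0$
elsewhere. By Step 1 and $\Lip(g)\le2$, we have $\sup|f|+\Lip(f)\le C\Lip(H)$. For
$j=0,1$, formula \eqref{tanaka} gives
\begin{align*}
\EE\int_0^\zeta f(Y)\,w(X)^je^{w(X)}dt&=\int fg\,(w\circ T)^j\,T'\,dy,\\
\EE\int_0^\zeta f(\wt Y)\,\wt w(X')^je^{\wt w(X')}dt
&=\int fg_{\wt Y}\,(\wt w\circ\wt T)^j\,\wt T'\,dy .
\end{align*}
By \eqref{C1}, the left sides differ by at most $C\xi\Lip(H)$. With \eqref{C2} we
obtain
\begin{equation}\label{C3}
\Big|\int_IH\,\big[(w\circ T)^jT'-(\wt w\circ\wt T)^j\wt T'\big]dy\Big|\le
C\xi\Lip(H),\qquad j=0,1.
\end{equation}

\smallskip\emph{Step 4: choice of $s$.}
Let $s$ be the mean of $\wt T-T$ over $I$, and put $\chi=\wt T-T-s$. Use
\eqref{C3} with $j=0$, taking $H'$ on $I$ to be $\operatorname{sgn}\chi$ minus its
mean. Integration by parts gives
\begin{equation}\label{C4}
\int_I|\chi|\,dy\le C\xi .
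\end{equation}
Since $\Lip(\chi)\le C$, it follows that $\sup_I|\chi|\le1/(4\kappa)$ when $\xi$
is small. Now $s+\chi(Y_0)=T(Y_0')-T(Y_0)$, whose absolute value lies in
$[1/(2\kappa),2\kappa]$. Hence $1/(4\kappa)\le|s|\le4\kappa$.

\smallskip\emph{Step 5: conclusion.}
Let $M=4\kappa(L+1)$. By the choice of $\Lambda$, the interval $T(I)$ contains
$[-M-1,M+1]$. So $\wt T(I)-s$ contains $[-M,M]$. Let $h$ be Lipschitz and
supported in $[-M,M]$, with $\int h=0$. Apply \eqref{C3} with $j=1$ and
$H=h\circ T$. In the second term replace $h(T(y))$ by $h(\wt T(y)-s)$. By
\eqref{C4}, this costs at most $C\xi\Lip(h)$. Change variables in both terms, and
note that $\wt w-w$ is constant. We obtain
\[
\Big|\int h(x)\,[w(x)-w(x+s)]\,dx\Big|\le C\xi\Lip(h).
\]
Given $h_1\in\cH_L$, take $h(x)=h_1(x/s)$ if $s>0$, and $h(x)=h_1(x/|s|-1)$ if
$s<0$. This gives $\gamma_w(0,|s|)\le C\xi$. \qed

\section{Proof of Proposition \ref{p.gauss}}\label{s.gauss}

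We use the spectral representation of a process with stationary increments
\cite{Yag}. There are $a\ge0$ and a measure $\nu$ on $(0,\infty)$, with
$\int(1\wedge k^2)\,\nu(dk)<\infty$, such that
\[
\EE\Big|\int W\,dm\Big|^2=a\Big|\int v\,m(dv)\Big|^2
+\int\Big|\int e^{ikv}m(dv)\Big|^2\nu(dk)
\]
for every compactly supported finite signed measure $m$ of total mass zero. In
particular $\psi(s)=as^2+\int|e^{iks}-1|^2\nu(dk)$. Below, $r$ and $s$ are small
enough for each use of \eqref{scaling}.

\smallskip\emph{Step 1: $\nu$ charges every scale.}
For $K>1$, \eqref{scaling} gives
\[
as^2+\int_{k<1/(Ks)}|e^{iks}-1|^2\nu(dk)\le CK^{-2}\psi(Ks)\le
CK^{\alpha_2-2}\psi(s).
\]
Since $1-t^{-1}\sin t\ge1/7$ for $t\ge1$, we also have
\[
\nu((K/s,\infty))\le\frac{CK}s\int_0^{s/K}\psi(v)\,dv\le CK^{-\alpha_1}\psi(s).
\]
The constants do not depend on $K$. Fix $K$ so large that these two ranges,
together with $as^2$, contribute at most half of $\psi(s)$. Then
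$\nu([1/(Ks),K/s])\ge\psi(s)/8$. Replacing $s$ by $K^{3l}s$, we get
\begin{equation}\label{G1}
\nu\{k:ks\in J_l\}\ge c\psi(s),\qquad J_l=[K^{-3l-1},K^{-3l+1}],\quad
l=1,\dots,5 .
\end{equation}
The $J_l$ are disjoint compact subintervals of $(0,1)$.

\smallskip\emph{Step 2: a small ball estimate for fixed $s$.}
Take $G$ and $\Psi$ from Section \ref{s.CD}. For a unit vector $(c_1,\dots,c_5)$,
put $\mathsf p(t)=\sum_jc_je^{ijt}$. This function has at most four zeros in
$(0,1)$. By compactness, $\sum_l\min_{J_l}|\mathsf p|^2\ge c$, uniformly over unit
vectors. Also $|\widehat\Psi|\ge c$ on each $J_l$. By \eqref{G1},
\[
\EE\Big|\sum_{j=1}^5c_jG(j,s)\Big|^2\ge
\int|\mathsf p(ks)|^2|\widehat\Psi(ks)|^2\nu(dk)\ge c\psi(s).
\]
So for $r\le s\le2r$, the Gaussian vector $(\psi(r)^{-1/2}G(j,s))_{j=1}^5$ has a
density bounded by a constant. Thus
\begin{equation}\label{G2}
P\Big(\max_{1\le j\le5}|G(j,s)|\le2t\sqrt{\psi(r)}\Big)\le Ct^5,\qquad t>0.
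\end{equation}

\smallskip\emph{Step 3: the minimum over $s$.}
Since $\int\Psi=0$, we can write
\[
G(j,s)=\int s^{-1}\Psi(v/s-j)\,[W(x+v)-W(x)]\,dv .
\]
Differentiating the kernel, we find for $r\le s\le2r$ and $1\le j\le5$ that
\[
|\partial_sG(j,s)|\le\frac{\sqrt{\psi(r)}}r\,\Xi,\qquad
\Xi=\frac C{r\sqrt{\psi(r)}}\int_0^{14r}|W(x+v)-W(x)|\,dv .
\]
By \eqref{scaling} and Minkowski's inequality, $\EE\,\Xi^3\le C$.

Let $0<t\le1$, and take a grid in $[r,2r]$ with mesh at most $t^2r$ and at most
$3t^{-2}$ points. Suppose that $D(x,r)\le t\sqrt{\psi(r)}$ and $\Xi\le1/t$. By
\eqref{G}, the event in \eqref{G2} then occurs at some grid point. Hence
\[
P\big(D(x,r)\le t\sqrt{\psi(r)}\big)\le P(\Xi>1/t)+Ct^{-2}t^5\le Ct^3 .
\]
Integrating this bound gives $\EE[\psi(r)/D(x,r)^2]\le C$. \qed

\end{document}
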